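\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\D{\mathbb{D}}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\cW{\mathcal W}
\def\vv{\mathbf v}
\def\fg{\mathfrak g}
\def\so{\mathfrak{so}}
\def\wT{\widetilde T}
\def\pt{\mathrm{pt}}
\def\ST{\mathrm{ST}}
\def\OO{\mathrm{O}}
\def\SO{\mathrm{SO}}
\def\phi{\varphi}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\Stab}{Stab}
\def\nch{\overline{\ch}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

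\begin{document}

\title[Lagrangian correspondences between moduli spaces]{Lagrangian Correspondences Between Moduli Spaces of Stable Objects on a K3 Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a product of moduli spaces of stable objects on a projective K3 surface, consider the locus where the second Chern classes add up to a multiple of the Beauville--Voisin class. We prove that its Lagrangian components span exactly the invariants of an orthogonal or special orthogonal group acting on cohomology. It follows that any two moduli spaces of the same dimension are related by a Lagrangian cycle which identifies their rational cohomology rings. We also deduce Voisin's conjecture on coisotropic classes for all smooth moduli spaces on a very general polarized K3 surface up to codimension $230$, and in every codimension when the Picard number is at least $19$.
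\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective K3 surface, $\vv$ a primitive Mukai vector with $\vv^2=2n-2>0$, and $\sigma\in\Stab^\dagger(X)$ a $\vv$-generic stability condition. By a \emph{moduli space} we always mean a space $M_\sigma(\vv)$ of this kind. It is a projective hyperk\"ahler variety, deformation equivalent to the Hilbert scheme $X^{[n]}$, and the Mukai homomorphism $\theta_\vv$ identifies $\vv^\perp$ with its second cohomology. This goes back to Mukai, O'Grady, Huybrechts, Yoshioka and Bayer--Macr\`i. Bottini \cite{Bot} gives a proof which reaches the Hilbert scheme by derived equivalences, wall-crossing and deformations of $X$.

The deformations cannot be avoided, since $M_\sigma(\vv)$ is usually not birational to $X^{[n]}$, and they lose track of subvarieties and of rational equivalence. We compare the moduli spaces without moving $X$, using Lagrangian cycles in place of birational maps.

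Cohomology, Chow groups and N\'eron--Severi groups have rational coefficients unless otherwise stated. Let $o\in\CH_0(X)$ be the Beauville--Voisin class and put $A_0:=\CH_0(X)/\Q o$. To an object $E$ we attach $c(E):=c_2(E)\in A_0$, and to a point $x\in X$ its class $c(x)\in A_0$. On a product we add these functions. If $M$ and $N$ are products of moduli spaces and copies of $X$, the locus
\[
R(M,N):=\{(x,y)\in M\times N\mid c(x)=c(y)\}
\]
is a countable union of subvarieties, all isotropic for the difference of the symplectic forms.

Let $T\subset H^2(X)$ be the transcendental part, let $\tau:=\dim T=22-\rho(X)$, and equip
\[
\wT:=H^0(X)\oplus T\oplus H^4(X)
\]
with the Mukai pairing. The Lefschetz operators of the classes in $T$ generate an action of $\so(\wT)$ on $H^*(M)$, and monodromy gives an action of $\OO(T)$. Both are recalled below.

\begin{Thm}[Main Theorem]\label{main}
There is a group $G_X$, equal to $\SO(\wT)$ or to $\OO(\wT)$ and depending only on $X$, such that the following holds for all finite products $M,N$ of moduli spaces and copies of $X$.
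\begin{enumerate}
\item The two actions above come from an action of $\OO(\wT)$ on $H^*(M)$.
\item A linear map $H^*(M)\to H^*(N)$ is induced by a rational combination of Lagrangian subvarieties contained in $R(M,N)$ if and only if it is $G_X$-equivariant.
\end{enumerate}
If $X$ is dominated by a Kummer surface, for example if $\rho(X)\geq 19$, then $G_X=\SO(\wT)$.
\end{Thm}

Thus every $\OO(\wT)$-equivariant map comes from such a cycle, on every K3 surface. We do not decide which of the two groups occurs for a general $X$. This depends on whether a single class, the determinant of $\wT$, can be realized. The first application does not depend on the answer.

\begin{Thm}\label{ring}
Let $M$ and $M'$ be moduli spaces of the same dimension on $X$. There is a rational combination of Lagrangian subvarieties of $M\times M'$, contained in
\[
\{(E,E')\mid c_2(E)-c_2(E')\in\Q o\},
\]
which induces a graded ring isomorphism $H^*(M)\to H^*(M')$ preserving the Chern classes.
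\end{Thm}

For birational hyperk\"ahler manifolds, Huybrechts \cite{Huy} obtains a ring isomorphism from a limit of graphs. For arbitrary moduli spaces of sheaves, Markman \cite{Mar08} constructs ring isomorphisms from Chern classes, with no information on their support. On the other side, the work of O'Grady \cite{OG} and Shen--Yin--Zhao \cite{SYZ} provides a component of $R(M,X^{[n]})$ which dominates both factors; this compares zero-cycles and holomorphic forms. Theorem \ref{ring} says that the Lagrangian components, taken together, compare all of the cohomology.

The second application is to a conjecture of Voisin. Let $M$ be a projective hyperk\"ahler variety of dimension $2n$ with symplectic form $\omega_M$. For $0\le i\le n$, let $S_iM$ be the set of points whose orbit under rational equivalence has dimension at least $i$. Let $C^i(M)\subset H^{2i}(M)$ be the span of the classes of the codimension $i$ subvarieties of $M$ contained in $S_iM$. A Hodge class $z\in H^{2i}(M)$ is \emph{coisotropic} if $\omega_M^{n-i+1}z=0$. The elements of $C^i(M)$ are coisotropic, and Voisin conjectures the converse \cite[Conjecture 3.1]{Voi16}.

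\begin{Thm}\label{coiso}
Let $M$ be a moduli space of dimension $2n$ on $X$. Then $C^i(M)$ is the space of coisotropic classes of degree $2i$ fixed by $G_X\cap\OO(T)$. In particular, Voisin's conjecture holds for $M$ in degree $2i$ whenever both of the following conditions are satisfied:
\begin{enumerate}
\item[(a)] $i=n$, or the Hodge group of $T$ is $\SO(T)$;
\item[(b)] $2i<\tau(\tau+1)$, or $X$ is dominated by a Kummer surface.
\end{enumerate}
\end{Thm}

For a very general polarized K3 surface this covers every $\vv$ and every $i\le230$, and so all degrees when $\dim M\le 460$. If $\rho(X)\ge19$ the Hodge group is $\SO(T)$ by \cite{Zar}, and we obtain all degrees in all dimensions. Voisin proved the case $i=2$ for Hilbert schemes of a very general K3 surface \cite{Voi16}. Subvarieties of the required kind were constructed in each codimension in \cite{KLM} for Hilbert schemes and in \cite{SYZ} for all moduli spaces. The Hodge conjecture for products of K3 surfaces, announced in \cite{OAI}, does not control the support of the cycles, and we do not use it.

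The proof of the Main Theorem rests on four kinds of correspondences:
\begin{enumerate}
\item surfaces in $X\times X$ on which $c(y)=a\,c(x)$ for an integer $a\neq0$;
\item the incidence varieties between $X^{[N]}$ and powers of $X$;
\item the limits of graphs attached to wall-crossing;
\item Hecke modifications at points of a rational curve.
\end{enumerate}
The first kind, together with classical invariant theory, settles the case of $X^m$. The second passes to Hilbert schemes, and the third lets us change the stability condition. The fourth replaces the deformations of \cite{Bot}. It gives a surjection from the cohomology of the moduli space with vector $(r,\Delta,s-1)$ onto that of the moduli space with vector $(r,\Delta,s)$. We may therefore lower $s$ until it equals $-1$, at the price of increasing the dimension. A spherical twist then produces a vector of rank one.

Several of these ideas come from elsewhere. Composing Lagrangian cycles inside an isotropic equivalence relation is the method of Steinberg correspondences, see \cite{MO}. Hecke correspondences were used by Nakajima \cite{Nak} and Baranovsky \cite{Bar} to construct Heisenberg actions. The vanishing of transcendental classes on a Lagrangian appears in \cite{Voi92}.

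\subsection*{Structure of the paper}
Sections \ref{sec:cycles} and \ref{sec:coh} collect the results that we quote. Section \ref{sec:powers} sets up the correspondences and treats the powers of $X$. Section \ref{sec:moves} deals with wall-crossing and Hecke modifications. Theorems \ref{main} and \ref{ring} are proved in Section \ref{sec:reduction}, and Theorem \ref{coiso} in Section \ref{sec:coiso}.

\section{Review: Zero-cycles on K3 surfaces}\label{sec:cycles}

Fix a symplectic form $\omega$ on $X$. The space $T$ is the smallest rational subspace of $H^2(X)$ whose complexification contains $\omega$. By \cite{BV}, all points on rational curves have class $o$, and products of divisors lie in $\Q o$. Rational curves span $\NS(X)$, by the theorem of Bogomolov--Mumford used there.

\begin{Defi}
A cycle $\phi\in\CH^2(X\times X)$ is \emph{point-preserving} if:
\begin{enumerate}
\item $\phi_*$ preserves $\Q o$ and induces an automorphism of $A_0$;
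\item this automorphism sends the class of each point to the class of a point;
\item $\phi^*\colon T\to T$ multiplies the intersection form by a non-zero scalar.
\end{enumerate}
\end{Defi}

\begin{Thm}[{\cite[Corollary 1.7]{OG}, \cite[Corollary 0.2]{SYZ}}]\label{filtration}
\leavevmode
\begin{enumerate}
\item Every non-zero integer multiple of the diagonal $\Delta_X$ is point-preserving.
\item For every autoequivalence or anti-autoequivalence $\Phi$ of $D^b(X)$ there is a point-preserving $\phi$ such that $c(\Phi(E))=\phi_*c(E)$ for all $E$.
\end{enumerate}
\end{Thm}

The cited results say that O'Grady's filtration is preserved by multiplication by integers and by derived equivalences. We only use its first two steps. In (2), $\phi$ is the codimension two part of the Mukai vector of the kernel, and it acts on $T$ by an isometry. The derived dual does not change $c(E)$.

\begin{Thm}[{\cite{MZ}}]\label{MZ}
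Two points $E,E'$ of a moduli space are rationally equivalent on it if and only if $c(E)=c(E')$.
\end{Thm}

\begin{Thm}[{\cite[Theorem 1.3 and Lemma 1.4]{Voi16}}]\label{leaves}
Let $M$ be a projective hyperk\"ahler variety of dimension $2n$, and let $Z\subset S_iM$ have codimension $i$ in $M$. Then $[Z]$ is coisotropic. There is a dominant rational map $Z\dashrightarrow B$ with $\dim B=2n-2i$ such that all points of a general fibre are rationally equivalent in $M$.
\end{Thm}

\section{Review: Cohomology of moduli spaces}\label{sec:coh}

Let $M$ be a hyperk\"ahler manifold of dimension $2n$. Let $h$ act on $H^k(M)$ as $k-2n$. Multiplication by a class in $H^2(M)$ of non-zero Beauville--Bogomolov square forms an $\mathfrak{sl}_2$-triple with $h$ and a unique operator of degree $-2$, see \cite{Ver,LL}.

\begin{Thm}[Markman]\label{monodromy}
Let $M$ be of $\mathrm{K3}^{[n]}$-type, $n\geq2$. There is a unique algebraic action of $\OO(H^2(M))$ on $H^*(M)$ with the following property: a monodromy operator which is trivial on the discriminant group of $H^2(M,\Z)$ coincides with the action of its restriction to $H^2(M)$.

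The action is by graded ring automorphisms. It is the standard one on $H^2(M)$, and it fixes the Chern classes and the class of a point. Parallel transport operators intertwine these actions.
\end{Thm}

On a moduli space of sheaves, the action of the integral isometries is constructed and compared with monodromy in \cite{Mar08}. For its extension to the algebraic group see also \cite[Section 2]{Obe}. The intrinsic formulation uses two more facts. A monodromy operator of $M$ is determined by its restriction to $H^2(M)$, a consequence of the Torelli theorem \cite{Mar21}. Moreover, the restrictions in question form an arithmetic group containing reflections, hence a Zariski dense subgroup of $\OO(H^2(M))$.

Now let $M=M_H(\vv)$ be a moduli space of stable sheaves of rank $r>0$, and let $\cE$ be its universal sheaf, possibly twisted. The normalized Chern character
\[
\nch(\cE):=\ch(\cE)\,e^{-c_1(\cE)/r}\in H^*(M\times X)
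\]
makes sense also in the twisted case, as an $r$-th root of $\ch(\cE^{\otimes r}\otimes\det\cE^{-1})$, with derived tensor products. Its components of degree $0$ and $2$ are $r$ and $0$. For $k\ge0$ and $\gamma\in H^*(X)$ put
\[
p_k(\gamma):=k!\int_X\nch_{k+2}(\cE)\,\gamma\ \in H^{2k+\deg\gamma}(M).
\]
Let $\D$ be the graded polynomial algebra on symbols $p_k(\gamma)$, linear in $\gamma$, where we omit the symbol $p_0(1)$ of degree zero. Its graded pieces are finite-dimensional. We let $\OO(T)$ act trivially on the algebraic part of $H^*(X)$, and on $\D$ by $g\,p_k(\gamma)=p_k(g\gamma)$. It acts on $H^*(M)$ through $\theta_\vv$ and Theorem \ref{monodromy}.

\begin{Thm}[{\cite{Mar02,Mar08}}]\label{generators}
The natural map $\D\to H^*(M)$ is surjective and $\OO(T)$-equivariant.
\end{Thm}

Indeed, by \cite{Mar02} the K\"unneth components of $\ch(\cE)$ generate $H^*(M)$. Nothing is lost by normalizing, because $\theta_\vv$ is onto $H^2(M)$ and does not change when $\ch(\cE)$ is multiplied by $e^\xi$ with $\xi\in H^2(M)$. By \cite{Mar08,Obe}, the diagonal action on $H^*(M\times X)$ fixes the Mukai vector of $\cE$ up to such a factor. Hence $\OO(T)$ fixes $\nch(\cE)$.

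\section{Null correspondences: Powers of the surface}\label{sec:powers}

In this section we define $G_X$ and prove the Main Theorem for the powers of $X$.

\subsection{Basic definitions and results}

\begin{Defi}
A \emph{marked variety} is a smooth projective variety $M$ with a cycle $\kappa\in\CH^2(M\times X)$ such that $\kappa^*\omega$ is a symplectic form. We write
\[
c(x):=\kappa_*[x]\in A_0,\qquad \mu:=\kappa^*\colon T\to H^2(M).
\]
A subvariety is \emph{null} if $c$ vanishes on it. We denote by $\cL(M)\subset H^*(M)$ the span of the classes of null subvarieties of dimension $\frac12\dim M$.
\end{Defi}

The zero set of $c$ is a countable union of closed subvarieties. So a subvariety is null as soon as $c$ vanishes on a dense open subset of it. By Mumford's theorem \cite{Mum}, null subvarieties are isotropic. Those of dimension $\frac12\dim M$ are therefore Lagrangian, and there are none of larger dimension.

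We mark $X$ by $\Delta_X$. We mark a moduli space by $-\ch_2$ of a quasi-universal family, divided by its similitude. This gives the function $c$ of the Introduction, and $\mu=\theta_\vv|_T$. A product is marked by the sum of the markings. If $\phi$ is point-preserving, $M^\phi$ denotes $M$ marked by $\phi\circ\kappa$; it has the same null subvarieties as $M$. We write $\overline M:=M^{-\Delta_X}$ and
\[
\cL(M,N):=\cL(\overline M\times N).
\]
We view the elements of $\cL(M,N)$ as linear maps $H^*(M)\to H^*(N)$ and call them \emph{null correspondences}.

\begin{Lem}\label{compose}
Null correspondences are closed under tensor product, transposition and composition.
\end{Lem}

\begin{proof}
The first two claims are clear. Let $\Gamma\subset\overline M\times N$ and $\Gamma'\subset\overline N\times P$ be null Lagrangians. The refined intersection product \cite[Chapter 8]{Ful} represents their composition by a cycle of dimension $\frac12\dim(M\times P)$ supported on the image of $\Gamma\times_N\Gamma'$. This image is null in $\overline M\times P$.
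\end{proof}

Taking $M$ to be a point, we see that $\cL(N,P)$ maps $\cL(N)$ to $\cL(P)$. For $t\in T$, let $L_t$ be multiplication by $\mu(t)$.

\begin{Lem}\label{killed}
If $Z$ is a Lagrangian subvariety of a marked variety, then $L_t[Z]=0$ for all $t\in T$. Consequently null correspondences commute with $h$ and with all $L_t$.
\end{Lem}

\begin{proof}
The set of $t$ with $L_t[Z]=0$ is a rational subspace of $T$ whose complexification contains $\omega$. For the second claim, apply the first to $\overline M\times N$.
\end{proof}

Call a marked variety \emph{admissible} if it is a product of marked K3 surfaces and marked varieties of $\mathrm{K3}^{[n]}$-type, on each of which $\mu$ multiplies the quadratic form by a non-zero scalar. On each factor $\OO(T)$ acts on $H^2$ through $\mu$, and trivially on $\mu(T)^\perp$. Hence it acts on $H^*(M)$ by ring automorphisms preserving the Poincar\'e pairing, using Theorem \ref{monodromy} for the factors of dimension at least four. A linear map between the cohomologies of two admissible varieties is \emph{equivariant} if it commutes with $h$, with all $L_t$ and with $\OO(T)$.

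On an admissible variety, $L_t$ and $h$ extend to an $\mathfrak{sl}_2$-triple $(L_t,h,\Lambda_t)$ whenever $t^2\neq0$. A vector of weight zero killed by $L_t$ is killed by $\Lambda_t$. For the same reason, a map commuting with $h$ and $L_t$ commutes with $\Lambda_t$.

On $H^*(X)=\wT\oplus\NS(X)$, these operators kill $\NS(X)$ and generate
\[
\fg:=\so(\wT)=\fg_{-2}\oplus\big(\so(T)\oplus\Q h\big)\oplus\fg_2,\qquad \fg_{\pm2}\cong T.
\]
The algebraic group $\OO(\wT)$ is generated by $\SO(\wT)$ and $\OO(T)$. So for maps between powers of $X$, equivariant means $\OO(\wT)$-equivariant. Lemma \ref{killed} gives
\begin{equation}\label{upper}
\cL(X^m)\subset H^*(X^m)^{\SO(\wT)}.
\end{equation}

\subsection{Orthogonal invariants}

\begin{Lem}\label{surface}
Let $\phi$ be point-preserving and let $u$ be a linear endomorphism of $\NS(X)$. There is an equivariant element of $\cL(X,X^\phi)$ which maps $\wT$ isomorphically to itself and restricts to $u$ on $\NS(X)$.
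\end{Lem}

\begin{proof}
The zero set of $c$ on $\overline X\times X^\phi$ surjects onto $X^\phi$, because $\phi$ is point-preserving. One of its countably many components, say $\Sigma$, is therefore dominant over $X^\phi$. Being isotropic, $\Sigma$ is a surface. Let $d>0$ be its degree over $X^\phi$. Then $\Sigma_*(1)=d$, and Lemma \ref{killed} gives
\[
\Sigma_*(t)=d\,\phi^*t,\qquad \Sigma_*(t\,t')=d\,\phi^*t\cdot\phi^*t'\qquad(t,t'\in T).
\]
Thus $\Sigma_*$ is an equivariant isomorphism on $\wT$. It also preserves $\NS(X)$. Products $C\times C'$ of rational curves are null, act by zero on $\wT$, and span the endomorphisms of $\NS(X)$. We add a suitable combination of them to $\Sigma$.
\end{proof}

\begin{Prop}\label{powers}
There is a group $G_X\in\{\SO(\wT),\OO(\wT)\}$ such that $\cL(X^m)=H^*(X^m)^{G_X}$ for every $m$.
\end{Prop}

\begin{proof}
We have $\cL(X)=\NS(X)$. Apply Lemma \ref{surface} with $\phi=-\Delta_X$ and $u=0$. Since $\cL(X,\overline X)=\cL(X^2)$, we get a non-zero element of $\cL(X^2)$ lying in $\wT\otimes\wT$. By \eqref{upper}, and since $\dim\wT\geq4$, it is a multiple of the tensor $q^{-1}$ dual to the Mukai pairing.

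By the first fundamental theorem for the orthogonal group \cite{Wey}, the $\OO(\wT)$-invariants in $(\wT\oplus\NS(X))^{\otimes m}$ are spanned by tensor products of copies of $q^{-1}$ and elements of $\NS(X)$, with the factors permuted arbitrarily. So they all lie in $\cL(X^m)$. Lemma \ref{surface} with $u=\mathrm{id}$ allows us to replace some factors by $\overline X$. Hence every $\OO(\wT)$-equivariant map $H^*(X^m)\to H^*(X^{m'})$ is a null correspondence.

If every $\cL(X^m)$ consists of $\OO(\wT)$-invariants, set $G_X:=\OO(\wT)$. Otherwise take an element which is not invariant and subtract its invariant part. By \eqref{upper} we obtain $0\neq z\in\cL(X^m)$ on which $\OO(\wT)$ acts by the determinant. By complete reducibility, any class in any $H^*(X^{m'})$ with this character is the image of $z$ under an equivariant map, and so lies in $\cL(X^{m'})$. In this case set $G_X:=\SO(\wT)$.
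\end{proof}

\subsection{The determinant}

A K3 surface with $\rho\geq19$ has a Shioda--Inose structure \cite{Mor}, and is therefore dominated by a Kummer surface \cite{Ma}.

\begin{Prop}\label{kummer}
If there is a dominant rational map $\Km(A)\dashrightarrow X$ for an abelian surface $A$, then $G_X=\SO(\wT)$.
\end{Prop}

\begin{proof}
Let $\pi\colon A\dashrightarrow X$ be the composite. Mark $A$ and $\Km(A)$ by the closures of the graphs of their maps to $X$. The graphs of $\pi$ and of $A\dashrightarrow\Km(A)$ are then null correspondences. A dominant rational map of K3 surfaces is \'etale where it is defined, so it sends rational curves to rational curves. Hence the rational curves of $\Km(A)$ are null. Pulling back, we find $\cL(A)\supset\NS(A)$. Using the exceptional curve over the origin, we find $c(0)=0$.

The function $c\colon A\to A_0$ is even. By Bloch's theorem \cite{Blo}, the Pontryagin product of three zero-cycles of degree zero on $A$ vanishes, so $c$ is polynomial of degree at most two. Thus $c$ is a quadratic form.

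Let $g\in\OO_4(\Q)$ be an orthogonal matrix, and let $d>0$ be an integer such that $dg$ is integral. Since $c$ is quadratic, the abelian subvariety
\[
\{(dx,dgx)\mid x\in A^4\}\subset\overline{A}{}^4\times A^4
\]
is null. Put $V:=H^1(A)$. This subvariety acts on $H^*(A^4)=\bigwedge(V\otimes\Q^4)$ as a non-zero multiple of the natural action of $g$.

The Lie algebra $\so(V\oplus V^*)$ acts on $H^*(A)=\bigwedge V$ by the spin representation, and diagonally on $H^*(A^4)$. By skew Howe duality \cite{How}, its commutant on $H^*(A^4,\C)$ is spanned by $\OO_4(\C)$. As $\OO_4(\Q)$ is Zariski dense in $\OO_4(\C)$, every rational endomorphism in the commutant belongs to $\cL(A^4,A^4)$.

The spin representation preserves the eight-dimensional space $H^{\mathrm{ev}}(A)$, its Mukai pairing, and a generator $\Omega$ of $\bigwedge^8H^{\mathrm{ev}}(A)$. Pairing with the first four slots turns $\Omega$ into an endomorphism of $H^{\mathrm{ev}}(A)^{\otimes4}$. Extended by zero on the K\"unneth summands with an odd factor, it lies in the commutant. So $\cL(\overline A{}^4\times A^4)$ contains $\Omega$, up to changing the sign of $H^2(A)$ in the first four slots.

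Contract $\rho(A)$ of the slots with a basis of $\NS(A)\subset\cL(A)$, and apply $\pi_*$ to the other $8-\rho(A)=\tau+2$ slots. The map $\pi_*$ is an isomorphism from $H^0(A)\oplus T(A)\oplus H^4(A)$ to $\wT$. Up to the same signs, the result is thus a generator of $\bigwedge^{\tau+2}\wT$. By Lemma \ref{compose} it lies in $\cL$ of a product of copies of $X$ and $\overline X$. The group $\OO(T)$ acts on it by the determinant. Lemma \ref{surface} transports it to $\cL(X^{\tau+2})$, so $G_X\neq\OO(\wT)$.
\end{proof}

\section{Wall-crossing and Hecke modifications}\label{sec:moves}

\begin{Defi}
An admissible variety $M$ is \emph{spanned} by admissible varieties $N_j$ if there are finitely many equivariant $\Psi_j\in\cL(N_j,M)$ whose images span $H^*(M)$. It is \emph{good} if it is spanned by powers of $X$.
\end{Defi}

By Lemma \ref{compose}, a product of good varieties is good, and so is a variety spanned by good ones. Applying one point-preserving $\phi$ to all markings changes neither the null correspondences nor the equivariant maps. Since $X^\phi$ is good by Lemma \ref{surface}, it follows that $M^\phi$ is good whenever $M$ is. We will show that all moduli spaces are good.

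\subsection{Wall-crossing}

\begin{Lem}\label{birational}
Let $f\colon M\dashrightarrow M'$ be a birational map between admissible varieties of $\mathrm{K3}^{[n]}$-type, with $c(f(x))=c(x)$ for general $x$. Then $\cL(M,M')$ contains an equivariant isomorphism.
\end{Lem}

\begin{proof}
By \cite[Theorem 2.5]{Huy}, $M$ and $M'$ are the central fibres of smooth proper families $\cM,\cM'$ over a disc, with a bimeromorphic map $\cM\dashrightarrow\cM'$ which extends $f$ and is an isomorphism on the other fibres. The limit of the graphs is a cycle $\Gamma$ of dimension $2n$ on $M\times M'$. It contains the graph of $f$, and $\Gamma_*$ is a parallel transport operator.

After shrinking the disc, resolve $\cM\dashrightarrow\cM'$ by a sequence of blow-ups of $\cM$ with smooth centres. The fibres of such a sequence are connected by chains of rational curves. Hence, for every $x\in M$, the function $c$ is constant on
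\[
\{y\in M'\mid (x,y)\in\mathrm{Supp}\,\Gamma\}.
\]
This set contains a point $y$ with $(x,y)$ in the closure of the graph of $f$, and that closure is null. So the constant value is $c(x)$, and all components of $\Gamma$ are null.

By Lemma \ref{killed} we have $\Gamma_*\mu(t)=\mu(t)$ for $t\in T$. Theorem \ref{monodromy} now shows that $\Gamma_*$ commutes with $\OO(T)$.
\end{proof}

\begin{Prop}\label{walls}
Whether $M_\sigma(\vv)$ is good does not depend on the generic $\sigma\in\Stab^\dagger(X)$. It does not change if $\vv$ is transformed by a shift, by tensoring with a line bundle, or by the spherical twist $\ST_{\cO_X}$.
\end{Prop}

\begin{proof}
By \cite[Theorem 1.1]{BM}, the moduli spaces for two generic stability conditions are related by a birational map $M\dashrightarrow M'$ of the form $E\mapsto\Phi(E)$, with $\Phi$ an autoequivalence or anti-autoequivalence. The three listed functors preserve $\Stab^\dagger(X)$, see \cite[Section 2.3]{Bot}, so they give isomorphisms of this form.

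In each case let $\phi$ be attached to $\Phi$ by Theorem \ref{filtration}. If $M$ is good, so is $M^\phi$, and Lemma \ref{birational} applies to $M^\phi\dashrightarrow M'$. The converse follows by using $\Phi^{-1}$.
\end{proof}

\subsection{Hecke modifications}

\begin{Prop}\label{hecke}
Let $M=M_H(r,\Delta,s)$ and $M'=M_H(r,\Delta,s-1)$ be moduli spaces consisting of slope stable sheaves of rank $r>0$. Then $M$ is spanned by $M'$.
\end{Prop}

\begin{proof}
Let $\dim M=2n$, so that $\dim M'=2n+2r$. Let $C\cong\P^1$ be the normalization of a rational curve in $X$, and let $\eta\in H^2(C)$ be the class of a point. We also write $C$ for the class of its image in $\NS(X)$.

\textbf{The correspondence.} Let $P=\P(\cE|_{M\times C})$ be the scheme of rank one quotients. It parametrizes $E\in M$, $x\in C$ and a surjection from $E$ to the skyscraper sheaf at the image of $x$. The kernel $E'$ is slope stable, so there are morphisms
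\[
\pi\colon P\to M\times C,\qquad \pi'\colon P\to M'.
\]
We have $c(E')=c(E)$, since the point lies on a rational curve.

The sheaf $\cE$ is flat over $M$ with torsion-free fibres, so it has a locally free resolution $0\to\cW_1\to\cW_0\to\cE\to0$. Then $P$ is the zero scheme of a section of $\cW_1^\vee(1)$ on $\P(\cW_0|_{M\times C})$. The localized top Chern class is a cycle $[P]$ on $P$ of dimension $2n+r=\frac12\dim(M'\times M)$. Its image is a null correspondence
\[
\Psi\colon H^*(M')\to H^*(M),\qquad \Psi(\alpha)=\int_C\pi_*\big(\pi'^*\alpha\cap[P]\big).
\]
These constructions make sense when $\cE$ is twisted, and so does the class
\[
z:=c_1(\cO(1))-\tfrac1r\pi^*c_1(\cE|_{M\times C})\in H^2(P).
\]
The identities below can be checked after pulling back to a Brauer--Severi variety over $M$ on which the twist is trivial. So we compute as in the untwisted case.

\textbf{A formula for $\Psi$.} On $P\times X$, the kernel $\cE'$ differs from $\cE$ by $\cO(1)$ tensored with the pull-back of $\cO_{\Delta_X}$. We have $\ch(\cO_{\Delta_X})=[\Delta_X]-2\,\pt\times\pt$, and the second term vanishes on $C\times X$. Also $c_1(\cE')=c_1(\cE)$. Therefore $\nch(\cE')=\nch(\cE)-e^z[\Delta_X]$, which gives
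\begin{equation}\label{shift}
\pi'^*p_k(\gamma)=p_k(\gamma)-z^k\,\gamma|_C .
\end{equation}
The push-forward $\pi_*(z^{r-1+j}\cap[P])$ is the $j$-th Segre class attached to $\nch(\cE)|_{M\times C}$. It is $0$ for $j<0$ and $1$ for $j=0$. For $j>0$ it is a universal polynomial without constant term in the classes
\[
k!\,\nch_{k+2}(\cE)|_{M\times C}=p_k(\pt)+\eta\,p_k(C).
\]
Write it as $a_j+\eta\,b_j$ with $a_j,b_j\in\D$. Then $a_j$ involves only the $p_k(\pt)$, and $b_j$ only the $p_k(\pt)$ and $p_k(C)$. Moreover $b_j=0$ for $j\leq0$.

Choose a basis of $H^*(X)$ consisting of $1$, $\pt$, a class $D\in\NS(X)$ with $D\cdot C=1$, a basis of $C^\perp\cap\NS(X)$, and a basis of $T$. By \eqref{shift}, $\Psi$ lifts to the following linear map $\widehat\Psi\colon\D\to\D$ of degree $-2r$. In a polynomial, substitute
\[
p_k(1)\mapsto p_k(1)-z^k,\qquad p_k(D)\mapsto p_k(D)-z^k\eta,
\]
and leave the other variables alone. Expand, replace each $z^{r-1+j}$ by $a_j+\eta b_j$, and take the coefficient of $\eta$, with $\eta^2=0$.

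The variables $p_k(t)$ with $t\in T$ are neither changed nor introduced by this rule. So $\widehat\Psi$ commutes with $\OO(T)$, and by Theorem \ref{generators} so does $\Psi$. Together with Lemma \ref{killed}, this shows that $\Psi$ is equivariant.

\textbf{Surjectivity.} By Theorem \ref{generators} it suffices to prove that $\widehat\Psi$ is surjective. Give the variables $p_k(\pt)$ weight $1$, the variables $p_k(1)$ weight $-1$, and all others weight $0$. All monomials of $a_j$ and $b_j$ have non-negative weight, and those of $a_j$ have positive weight if $j>0$.

Let $F$ be a monomial of weight $w$, and expand $\widehat\Psi(F)$. A term in which some $p_k(1)$ has been replaced by $-z^k$ has weight greater than $w$. The term in which nothing has been replaced is $b_{1-r}F=0$. In the remaining terms exactly one $p_k(D)$ has been replaced, and their sum is
\[
-\sum_k a_{k-r+1}\,\frac{\partial F}{\partial p_k(D)}.
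\]
Hence
\[
\widehat\Psi(F)=-\frac{\partial F}{\partial p_{r-1}(D)}+(\text{terms of weight}>w).
\]
The derivative is surjective and preserves weights. Only finitely many weights occur in each degree of $\D$, so descending induction on the weight shows that $\widehat\Psi$ is surjective.
\end{proof}

\section{Reduction to the Hilbert scheme}\label{sec:reduction}

\begin{Lem}\label{hilb}
The Hilbert scheme $X^{[N]}$ is good for every $N\geq 2$.
\end{Lem}

\begin{proof}
For a partition $\lambda=(\lambda_1,\dots,\lambda_l)$ of $N$, let $\Gamma_\lambda\subset X^l\times X^{[N]}$ be the closure of the set of $(x_1,\dots,x_l,\xi)$ where the $x_j$ are distinct and $\xi$ has cycle $\sum\lambda_jx_j$. It has dimension $N+l$, and the images of the $\Gamma_{\lambda*}$ span $H^*(X^{[N]})$, see \cite{Nak,dCM}. If we mark the $j$-th factor by $\lambda_j\Delta_X$, then $\Gamma_\lambda$ is a null correspondence, and its source is good.

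These correspondences exist in families of K3 surfaces, projective or not. So they commute with the monodromy group of $X$, which is Zariski dense in $\OO(H^2(X))$. The induced monodromy operators of $X^{[N]}$ fix the class of the exceptional divisor, and so are trivial on the discriminant group. By Theorem \ref{monodromy}, the $\Gamma_{\lambda*}$ commute with $\OO(H^2(X))$, and in particular with $\OO(T)$.
\end{proof}

\begin{Lem}\label{vector}
Let $\vv$ be primitive with $\vv^2>0$. Using shifts, line bundles and $\ST_{\cO_X}$, we can transform $\vv$ into $(r,\Delta,s)$, where $r,s>0$ and no prime divides both $r$ and $\Delta$.
\end{Lem}

\begin{proof}
The twist $\ST_{\cO_X}$ sends $(r,\Delta,s)$ to $(-s,\Delta,-r)$. If $r=0$, then $\Delta\neq0$, so we can make $s\neq0$ with a line bundle and apply the twist. After a shift we may thus assume $r>0$.

Let $H$ be a primitive ample class. Tensoring with $kH$ gives $(r,\Delta_k,s_k)$, where
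\[
\Delta_k=\Delta+rkH,\qquad s_k=s+k\,\Delta\cdot H+rk^2H^2/2.
\]
Suppose that a prime $p$ divides $\Delta_k$ and $s_k$. Then $p$ divides $\vv^2$, and $p\nmid r$ by primitivity. For each of these finitely many primes, $p\mid\Delta_k$ holds for at most one residue class of $k$ modulo $p$. By the Chinese remainder theorem we can choose $k$ outside all these classes, and so large that $s_k>0$. Now $\ST_{\cO_X}[1]$ gives the vector $(s_k,-\Delta_k,r)$, which has the required form.
\end{proof}

\begin{Thm}\label{good}
Every moduli space is good.
\end{Thm}

\begin{proof}
By Proposition \ref{walls} we may take $\vv=(r,\Delta,s)$ as in Lemma \ref{vector}. The vectors $\vv_j=(r,\Delta,j)$, for $-1\le j\le s$, are primitive and have positive square. Choose a polarization $H$ lying on no wall for any of them. As $r$ and $\Delta$ are coprime, all slope semistable sheaves with these vectors are slope stable \cite[Section 4.C]{HL}. Each $M_H(\vv_j)$ is a moduli space in our sense, for a stability condition near the large volume limit.

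The twist $\ST_{\cO_X}$ sends $\vv_{-1}$ to $(1,\Delta,-r)$, and a line bundle takes this to $(1,0,1-N)$ for some $N\geq2$. So $M_H(\vv_{-1})$ is good by Lemma \ref{hilb} and Proposition \ref{walls}. Proposition \ref{hecke} shows in turn that $M_H(\vv_0),\dots,M_H(\vv_s)$ are good. Finally $M_\sigma(\vv)$ is good by Proposition \ref{walls}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $Y$ be a product of moduli spaces and copies of $X$, where some factors may carry the opposite marking. By Theorem \ref{good} there is an equivariant surjection
\[
\Psi\colon\bigoplus_jH^*(X^{m_j})\to H^*(Y)
\]
whose components are null correspondences. It commutes with $L_t$, $\Lambda_t$ and $\OO(T)$, so its kernel is stable under $\OO(\wT)$. The action of $\OO(\wT)$ therefore descends to $H^*(Y)$. It is independent of $\Psi$, being determined by $L_t$, $\Lambda_t$ and $\OO(T)$. This proves (1).

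We claim that
\begin{equation}\label{invariants}
\cL(Y)=H^*(Y)^{G_X}.
\end{equation}
As $G_X$ is reductive, $\Psi$ is surjective on invariants. So Proposition \ref{powers} and Lemma \ref{compose} give the inclusion $\supset$.

Conversely, let $z\in\cL(Y)$. It is $\SO(\wT)$-invariant by Lemma \ref{killed}. Suppose that $G_X=\OO(\wT)$. The transpose of $\Psi$ is injective, commutes with $\OO(T)$, and sends $z$ into $\bigoplus_j\cL(X^{m_j})$. The group $\OO(T)$ acts trivially on this space, so it fixes $z$. This proves \eqref{invariants}.

Now take $Y=\overline M\times N$. A class on $Y$ is killed by $h$ and all $L_t$ exactly when the associated map commutes with these operators. It is fixed by $\OO(T)$ exactly when the map commutes with $\OO(T)$. Thus \eqref{invariants} gives (2). The last assertion is Proposition \ref{kummer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ring}]
Let $\vv,\vv'$ be the two Mukai vectors. They have the same non-zero square. By Witt's theorem there is a rational isometry of the Mukai lattice which is the identity on $T$ and sends $\vv$ to $\vv'$. It gives an isometry $u\colon H^2(M)\to H^2(M')$ compatible with $\mu$.

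Since $M$ and $M'$ are deformation equivalent, there is a parallel transport operator $H^*(M)\to H^*(M')$. Composing it with the action of a suitable element of $\OO(H^2(M'))$, we get a graded ring isomorphism which extends $u$ and preserves the Chern classes. It commutes with $h$ and all $L_t$, and by Theorem \ref{monodromy} with $\OO(T)$. So it is $\OO(\wT)$-equivariant, and the Main Theorem applies.
\end{proof}

\section{Coisotropic classes}\label{sec:coiso}

Let $M$ be a moduli space of dimension $2n$, and put $K:=G_X\cap\OO(T)$.

\begin{Lem}\label{lowest}
Let $z\in H^{2i}(M)$ be a coisotropic class fixed by $K$, and let $m=n-i$. There is a $G_X$-equivariant map $H^*(X^m)\to H^*(M)$ sending $1$ to $z$.
\end{Lem}

\begin{proof}
We may assume $z\ne0$. In $\fg_\C$, the operator $L_\omega$ belongs to an $\mathfrak{sl}_2$-triple $(L_\omega,h',\Lambda')$. Here $h'$ acts as $1$ on $\omega$ and $\pt$, as $-1$ on $\bar\omega$ and $1$, and as zero on their orthogonal complement. The element $\Lambda'\in\fg_{-2}\otimes\C$ sends $\pt$ to a non-zero multiple of $\bar\omega$.

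We have $h'-\frac12h\in\so(T)_\C$, and $\so(T)$ kills $z$. Thus $h'z=-mz$. The hypothesis $L_\omega^{m+1}z=0$ then implies $\Lambda'z=0$. The annihilator of $z$ in $\fg_{-2}\cong T$ is a rational subspace whose complexification contains $\bar\omega$, so it is all of $\fg_{-2}$.

Both $z$ and $1\in H^*(X^m)$ are now killed by $\fg_{-2}\oplus\so(T)$, and both have $h$-eigenvalue $-2m$. They are lowest weight vectors of the same weight. Hence they generate absolutely irreducible $\fg$-modules, and there is a unique isomorphism between these modules sending $1$ to $z$. It commutes with $K$, because $K$ fixes both vectors. Extend it by zero on a $G_X$-stable complement.
\end{proof}

\begin{Lem}\label{det}
If $2i<\tau(\tau+1)$, every class in $H^{2i}(M)$ fixed by $\SO(T)$ is fixed by $\OO(T)$.
\end{Lem}

\begin{proof}
The isomorphism constructed for Theorem \ref{ring} is equivariant, so we may take $M=X^{[n]}$. By Theorem \ref{generators} it is enough to treat $\D$. Apart from invariant variables, $\D$ is generated by one copy of $T$ in each of the degrees $2,4,6,\dots$. The $\SO(T)$-invariants of these copies are generated by scalar products and determinants \cite{Wey}. A non-zero determinant involves $\tau$ different copies, so its degree is at least $2+4+\dots+2\tau=\tau(\tau+1)$.
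\end{proof}

\begin{proof}[Proof of Theorem \ref{coiso}]
Let $Z\subset S_iM$ have codimension $i$, and let $Z\dashrightarrow B$ be as in Theorem \ref{leaves}. Let $\Gamma\subset\overline M\times M$ be the closure of the set of pairs of points on a common general fibre. It is null and has dimension $2n$. By the Main Theorem, $\Gamma_*$ commutes with $K$. If $\ell$ is an ample class, then $K$ fixes $\ell^i$, and $\Gamma_*(\ell^i)$ is a positive multiple of $[Z]$. So $[Z]$ is a coisotropic class fixed by $K$.

Conversely, let $z$ be such a class, and put $m=n-i$. By Lemma \ref{lowest} and the Main Theorem, $z$ is a combination of classes $W_*(1)$, where $W\subset\overline X{}^m\times M$ is an irreducible null subvariety of dimension $m+n=2n-i$. If $W_*(1)\neq0$, then $W$ is generically finite over its image $Z\subset M$. In this case $Z$ has codimension $i$, and $W_*(1)$ is a multiple of $[Z]$.

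Every component of a fibre of $W\to X^m$ has dimension at least $n-m=i$. A component through a general point of $W$ is generically finite over its image in $M$, and $c$ is constant on that image. By Theorem \ref{MZ}, a general point of $Z$ lies in $S_iM$. Since $S_iM$ is a countable union of closed subsets, $Z\subset S_iM$. Hence $z\in C^i(M)$, and the first assertion is proved.

Now assume (a) and (b), and let $z$ be any coisotropic class of degree $2i$. If $i=n$, then $L_\omega z=0$. As in Lemma \ref{killed}, $z$ is killed by all $L_t$, so it is fixed by $\SO(\wT)$. If instead the Hodge group of $T$ is $\SO(T)$, use Theorem \ref{good} to lift $z$ to Hodge classes on powers of $X$. These are fixed by $\SO(T)$, and hence so is $z$. In both cases (b), together with Lemma \ref{det} or Proposition \ref{kummer}, shows that $K$ fixes $z$.
\end{proof}

\begin{Ex}
As a representation, $H^*(X^{[2]})\cong\mathrm{Sym}^2H^*(X)\oplus H^*(X)$. If $\rho(X)=1$, its space of invariants has dimension three. This agrees with the three independent constant cycle surfaces constructed in \cite{Voi16}.
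\end{Ex}

\begin{Rem}
Condition (a) is automatic in the middle degree. So if $2n<\tau(\tau+1)$, or if $X$ is dominated by a Kummer surface, the class of any Lagrangian subvariety of $M$ is a rational combination of classes of constant cycle Lagrangians. For arbitrary $X$ and $n$, and Lagrangians $Z\subset M$, equation \eqref{invariants} gives the same conclusion for $[Z]+g[Z]$, where $g\in\OO(T)$ is any reflection.
\end{Rem}

\end{document}
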